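\documentclass[11pt, oneside]{amsart}

\usepackage[english]{babel}
\usepackage{mathtools, amssymb, amsthm, hyperref}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{thm}[lemma]{Theorem}
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{theorem}{Theorem}
\newtheorem{rthm}{Theorem}
\newenvironment{reptheorem}[1]
{\renewcommand\therthm{\ref*{#1}}\rthm}{\endrthm}

\theoremstyle{definition}
\newtheorem{defn}[lemma]{Definition}
\newtheorem{rem}[lemma]{Remark}
\newtheorem*{claim}{Claim}

\DeclareMathOperator{\sym}{Sym}
\DeclareMathOperator{\alt}{alt}
\DeclareMathOperator{\id}{id}
\newcommand{\N}{\mathbb{N}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\wt}{\widetilde}
\renewcommand{\phi}{\varphi}

\begin{document}

\title[Zero simplicial volume and non-zero Euler characteristic]{Aspherical manifolds with zero simplicial volume and non-zero Euler characteristic}
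\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In every even dimension $n\geq 10$ we construct a closed oriented aspherical manifold whose simplicial volume vanishes and whose Euler characteristic does not. This answers a question of Gromov in the negative. The main tool is a way to kill the bounded cohomology of a finite aspherical complex by attaching finitely many cells of dimension at most two, while preserving asphericity and embedding the fundamental group. The same tool shows that every group of type $F$ embeds in a boundedly acyclic group of type $F$ with positive Euler characteristic.
\end{abstract}

\maketitle

\section{Introduction}

Few mechanisms are known that force bounded cohomology to vanish. A group is \emph{boundedly acyclic} if its bounded cohomology with trivial real coefficients is zero in all positive degrees. Amenable groups have this property \cite{Joh72}. Since the work of Matsumoto and Morita \cite{MM85}, many non-amenable examples have been obtained by displacement, that is, by producing commuting conjugates of a subgroup \cite{Mon22, CFLM23}. Some of them are finitely presented \cite{FLM21}, or even of type $F_\infty$ \cite{Mon22, WWZZ24}. A third mechanism is homogeneity. Building on the aligned chains of Bucher and Monod \cite{BM19}, Bargagnati and Bogliolo \cite{BB24} proved that Le Boudec's groups $G(F,F')$ are boundedly acyclic when $F'$ is 2-transitive. Their proof rests on an action on a tree which has amenable stabilizers and is transitive on the segments of each length. The last two mechanisms come with large direct products or with torsion. To our knowledge, no non-amenable boundedly acyclic discrete group with a finite-dimensional classifying space was known.

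This restriction matters for manifolds. The \emph{simplicial volume} $\|M\|$ of a closed oriented $n$-manifold is the $\ell^1$-seminorm of its real fundamental class, and it vanishes exactly when every bounded class of degree $n$ evaluates to zero on $[M]$ \cite{Gro82}. Gromov asked whether
\[\|M\|=0\quad\Longrightarrow\quad\chi(M)=0\]
for every closed oriented \emph{aspherical} manifold and, more strongly, whether $\|M\|=0$ forces all the $L^2$-Betti numbers to vanish \cite[p.~232]{Gro93}; see also \cite[Conjecture 14.1]{Luc02}. Sauer proved this conclusion when $M$ has an amenable open cover of multiplicity at most $n$ \cite{Sau09}. In the opposite direction, L\"oh, Moraschini and Raptis found counterexamples among aspherical spaces which are only homology equivalent to closed manifolds \cite{LMR22}. We refer to their article for a survey, and to \cite{BFR26} for recent work. Our main result settles the question.

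\begin{theorem}\label{main}
For every even $n\geq10$ there exists a closed oriented aspherical PL $n$-manifold $M$ such that $\|M\|=0$ and $\chi(M)\neq0$.
\end{theorem}

Since the Euler characteristic is the alternating sum of the $L^2$-Betti numbers, the $L^2$-version of the question also has a negative answer. By Schmidt's estimate \cite{Sch05}, these manifolds have positive integral foliated simplicial volume. The dimensions $4$, $6$ and $8$ are not covered by our construction.

The proof requires a vanishing mechanism that is compatible with finite classifying spaces. It is provided by the following result.

\begin{theorem}\label{killer}
Let $R$ be a finite wedge of circles. There exists a finite connected 2-complex $Y\supset R$ such that, for every aspherical CW-complex $B$ and every map $f\colon R\to B$, the space $Z=B\cup_fY$ has the following properties:
\begin{itemize}
\item[(1)] $Z$ is aspherical and $\pi_1(B)\to\pi_1(Z)$ is injective;
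\item[(2)] the restriction $H^n_b(\pi_1(Z);\R)\to H^n_b(f_*\pi_1(R);\R)$ is zero for all $n\geq1$.
\end{itemize}
\end{theorem}

The idea behind Theorem \ref{killer} is to impose the homogeneity of \cite{BM19, BB24} only on average. We write down equations whose solutions make all positive words of a given length statistically indistinguishable. These equations satisfy a small cancellation condition whatever their coefficients are. There are infinitely many of them, and we obtain a finite complex from Sapir's aspherical Higman embedding \cite{Sap14}.

Theorem \ref{killer} also produces boundedly acyclic groups of type $F$, that is, with a finite classifying space.

\begin{theorem}\label{typeF}
For every finite aspherical complex $K$ there exists a finite aspherical complex $Z$ of dimension $\max\{2,\dim K\}$ such that $\pi_1(Z)$ contains $\pi_1(K)$, $\pi_1(Z)$ is boundedly acyclic, and $\chi(Z)>0$.
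\end{theorem}

To deduce Theorem \ref{main}, we attach a thickening of $Y$ to a product of five surfaces, two of which have boundary, and we close up the result by reflections. The usual reflection trick of Davis \cite{Dav83, Dav08} may create simplicial volume. We avoid this by first inserting circles along $Y$, so that the complement of the product of surfaces is filled by essential tori, much as in the $F$-structures of Cheeger and Gromov \cite{CG86}. We then reflect in a way that respects the tori. Only the copies of the product of surfaces contribute to the Euler characteristic. They are also the only possible source of simplicial volume, and all bounded classes vanish on them.

\subsection*{Plan of the paper}
Section \ref{sec:equations} introduces the equations and proves the asphericity results. Section \ref{sec:bc} contains the two vanishing criteria that we need. In Section \ref{sec:toral} we adapt the reflection trick to manifolds stratified by tori. Theorems \ref{killer} and \ref{typeF} are proved in Section \ref{sec:groups}, and Theorem \ref{main} in Section \ref{sec:main}.

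\section{Equations over groups}\label{sec:equations}

From now on groups are discrete and aspherical spaces are connected. We repeatedly use that a graph of aspherical spaces with $\pi_1$-injective edge maps is aspherical and has $\pi_1$-injective vertex spaces \cite{SW79}.

Let $B$ be an aspherical CW-complex. A \emph{system of equations} over $\pi_1(B)$ is a set of words in some unknowns and in elements of $\pi_1(B)$, called coefficients. We \emph{adjoin} it to $B$ by wedging on a circle for each unknown and attaching a 2-cell for each word. Deleting the coefficients leaves a presentation, which we call the \emph{shape} of the system.

\begin{defn}
A presentation is \emph{diagrammatically reducible} if every combinatorial map from a cellulated 2-sphere to its presentation complex has a \emph{fold}, i.e., two 2-cells with a common edge which are mapped to the same 2-cell as mirror images across that edge.
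\end{defn}

Presentations which satisfy $C'(1/6)$ and have no proper powers among their relators are diagrammatically reducible \cite{Ger87}. The following lemma is known; its injectivity statement is due to Gersten \cite{Ger87}.

\begin{lemma}\label{adjoin}
Let $Z$ be obtained from an aspherical complex $B$ by adjoining a finite system whose shape is diagrammatically reducible. Then $Z$ is aspherical and $B$ is $\pi_1$-injective in $Z$.
\end{lemma}

\begin{proof}
Let $A$ be the presentation complex of the shape. By a theorem of Corson and Trace \cite[Theorem 2.4]{CT00}, every finite subcomplex of the universal cover $\wt A$ collapses to a graph. The cover $\widehat Z$ of $Z$ associated with the kernel of $\pi_1(Z)\to\pi_1(A)$ has a copy of $B$ for each vertex of $\wt A$, and its other cells correspond to the edges and the 2-cells of $\wt A$. Consider the part of $\widehat Z$ corresponding to a finite connected subcomplex of $\wt A$. Each collapse of a 2-cell through a free edge can also be performed there, so this part deformation retracts to a graph with a copy of $B$ at each vertex. Such a space is aspherical and the copies of $B$ are $\pi_1$-injective in it. By compactness the same holds for $\widehat Z$, and hence for $Z$.
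\end{proof}

\subsection{Equations with balanced labels}

We need many labelings of a finite set which overlap very little, although their statistics do not distinguish between small subsets. We obtain them from graphs of polynomials, as for Reed--Solomon codes.

\begin{lemma}\label{labels}
Let $E$ be a finite set and let $k\geq1$. One can compute a finite set $\mathcal A$ and a non-empty finite family $\Lambda$ of injective maps $E\to\mathcal A$ such that:
\begin{itemize}
\item[(i)] the images of two distinct members of $\Lambda$ share at most $k$ elements;
\item[(ii)] if $e_1,\dots,e_d\in E$ are distinct, $d\leq k$, and $\lambda$ is chosen uniformly in $\Lambda$, then the distribution of $(\lambda(e_1),\dots,\lambda(e_d))$ depends only on $d$.
\end{itemize}
\end{lemma}

\begin{proof}
Choose a prime $p\geq|E|!$, regard $E$ as a subset of $\F_p$, and fix an injection $\sigma\mapsto a_\sigma$ of $\sym(E)$ into $\F_p$. Set $\mathcal A=E\times\F_p$. For each $\sigma\in\sym(E)$ and each polynomial $q\in\F_p[z]$ of degree less than $k$, let
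\[\lambda_{\sigma,q}(e)=\bigl(\sigma(e),\ a_\sigma\,\sigma(e)^k+q(\sigma(e))\bigr).\]
The image of $\lambda_{\sigma,q}$ is the graph over $E$ of the polynomial $a_\sigma z^k+q(z)$. Distinct pairs $(\sigma,q)$ give distinct polynomials of degree at most $k$, which proves (i). In (ii), the first coordinates form a uniformly distributed tuple of $d$ distinct elements of $E$. Once $\sigma$ is fixed, the second coordinates are uniformly distributed in $\F_p^d$, by interpolation.
\end{proof}

Let $X$ be a finite non-empty alphabet. The free group on $X$ is residually finite. Hence for every $k\geq1$ we can find, by exhaustive search, a finite quotient $Q_k$ of it whose Cayley graph $\Theta_k$ has girth greater than $6k$. The vertex set of $\Theta_k$ is $Q_k$ and its edge set is $E_k=Q_k\times X$, where $(v,x)$ goes from $v$ to $vx$. Let $\mathcal A_k$ and $\Lambda_k$ be given by Lemma \ref{labels} for $E_k$ and $k$.

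\begin{defn}
Suppose that each $x\in X$ is assigned an element $\pi(x)$ of a group. The system $\mathcal E_k$ has as unknowns the elements of $\mathcal A_k$ and symbols $t_{\lambda,v}$, for $\lambda\in\Lambda_k$ and $v\in Q_k$. Its equations are
\begin{equation}\label{eq:system}
t_{\lambda,v}^{-1}\;\pi(x)\;t_{\lambda,vx}=\lambda(v,x),\qquad\lambda\in\Lambda_k,\quad(v,x)\in E_k.
\end{equation}
Different values of $k$ use disjoint sets of unknowns.
\end{defn}

The next proof is the usual argument of graphical small cancellation \cite{Gro03}.

\begin{lemma}\label{DR}
The shape of $\mathcal E_k$ is diagrammatically reducible.
\end{lemma}

\begin{proof}
The 2-cells of the shape are triangles, one for each pair $(\lambda,e)\in\Lambda_k\times E_k$. We call \emph{apex} of such a triangle the corner from which its two $t$-edges start. Suppose that there is a spherical diagram without folds. The initial ends of the $t$-edges occur only in apex corners, so around each vertex of the diagram either all the corners are apexes or none is. Erase the vertices of the first kind and all the $t$-edges. We obtain a cellulation of the sphere with edges labeled in $\mathcal A_k$, and with one face for each erased vertex.

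The triangles which make up a face all have the same $\lambda$, and they trace a closed edge path in $\Theta_k$, whose $\lambda$-labels are read along the boundary of the face. Since there are no folds, this path is cyclically reduced. Therefore its length exceeds $6k$, and any $k+1$ consecutive edges of it are distinct and carry distinct labels.

The two sides of an edge belong to faces with different $\lambda$. Otherwise, by injectivity of $\lambda$, the two adjacent triangles would form a fold. In particular, there is no vertex of degree one. Moreover, by Lemma \ref{labels}(i), an arc whose interior vertices have degree two has at most $k$ edges. Hence the 1-skeleton is not a circle. After suppressing the vertices of degree two, every vertex has degree at least $3$ and every face has at least $7$ sides. This contradicts Euler's formula.
\end{proof}

\subsection{Passing to a finite complex}

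\begin{defn}
Let $R$ be a finite wedge of circles. A map from $R$ to a connected complex $C$ is \emph{admissible} if, for every aspherical complex $B$ and every map $R\to B$, the double mapping cylinder $B\cup_RC$ is aspherical and $B$ is $\pi_1$-injective in it.
\end{defn}

\begin{thm}[{\cite[Theorem 1.1]{Sap14}}]\label{sapir}
If a group has a presentation with finitely many generators, a recursive set of relators and an aspherical presentation complex, then it embeds in the fundamental group of a finite aspherical 2-complex.
\end{thm}

We need a version of this theorem which is uniform in $B$. We obtain it by cutting the complex into six pieces whose fundamental groups are not affected by $B$.

\begin{prop}\label{finite}
Let $C$ be the complex of a presentation with infinitely many relators, given as the union of a computable increasing sequence of finite presentations. If $R\to C$ is admissible, then there exist a finite connected 2-complex $Y$ and a map $C\to Y$ such that the composition $R\to Y$ is admissible.
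\end{prop}

\begin{proof}
We fix an aspherical $B$ and a map $R\to B$. None of the choices below depends on them.

Triangulate $C$ by iterated barycentric subdivision. After one more subdivision, $C$ has a simplicial map to a triangle $\Delta$ which is injective on every simplex. We subdivide both $C$ and $\Delta$ once again, and we denote the resulting map by $\phi\colon C\to\Delta'$. For every simplex $\sigma$ of $\Delta'$, the subcomplex $C_\sigma=\phi^{-1}(\sigma)$ is a disjoint union of cones. Indeed, $\sigma$ is a chain $\sigma_0<\dots<\sigma_m$ of faces of $\Delta$, every simplex over some $\sigma_i$ has exactly one face over $\sigma_0$, and the barycenters of these faces are the cone points.

Let $V$ be the vertex set of $C$, let $D=C/V$, and let $D_\sigma$ be the image of $C_\sigma$. Up to homotopy, $B\cup_RD$ is the wedge of $B\cup_RC$ with some circles, so $R\to D$ is admissible. Sending the edge from $u$ to $v$ to $u^{-1}v$ defines a homomorphism from $\pi_1(D)$ to the free group on $V$. It kills the image of $\pi_1(C)$, so it extends to $\pi_1(B\cup_RD)$ by killing $\pi_1(B)$. Now $D_\sigma$ is homotopy equivalent to the wedge of circles formed by the edges of a maximal forest of $C_\sigma$, and these edges are sent to part of a basis of the free group on $V$. Thus each $D_\sigma$ is aspherical and $\pi_1$-injective in $B\cup_RD$.

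Next, we make the 1-skeleton finite. For each of the twelve edges $\varepsilon$ of $\Delta'$, the complex $D_\varepsilon$ is a wedge of circles $e_1,e_2,\dots$, which we number in order of appearance. We introduce two generators $a_\varepsilon,b_\varepsilon$ and substitute $a_\varepsilon^i b_\varepsilon a_\varepsilon^{-i}$ for $e_i$ in the attaching maps of all the 2-cells of $D$. This gives a presentation complex $D^+$ with $24$ generators and a map $D\to D^+$. Up to homotopy, $D^+$ is obtained from $D$ by attaching the mapping cylinders of the twelve $\pi_1$-injective maps $D_\varepsilon\to S^1\vee S^1$. Hence $B\cup_RD^+$ is a tree of aspherical spaces with $\pi_1$-injective edge maps, and $R\to D^+$ is admissible.

For each of the six triangles $\tau$ of $\Delta'$, let $D^+_\tau\subset D^+$ consist of the generators associated with the sides of $\tau$ and of the 2-cells coming from $D_\tau$. Up to homotopy, it is obtained from $D_\tau$ by attaching three of the mapping cylinders, so it is aspherical. Moreover, it is $\pi_1$-injective in $B\cup_RD^+$: the central vertex group $\pi_1(D_\tau)$ injects, the edge groups and the other vertex groups are unchanged, and so reduced words stay reduced. The set of relators of $D_\tau^+$ is recursive. Indeed, a relator records the numbers of three edges of $C$, and we can decide whether these span a triangle as soon as all three have appeared, since every triangle appears at the same stage as one of its edges.

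By Theorem \ref{sapir}, there are finite aspherical 2-complexes $K_\tau$ and $\pi_1$-injective cellular maps $D_\tau^+\to K_\tau$. Let $D^{++}$ be obtained from $D^+$ by attaching their six mapping cylinders. As before, $R\to D^{++}$ is admissible. Every 2-cell $e$ of $D^+$ lies in exactly one $D^+_\tau$, so it is a free face of the 3-cell $e\times(0,1)$ in the corresponding cylinder. Collapsing all these pairs, we deformation retract $D^{++}$ onto a finite 2-complex $Y$.
\end{proof}

\section{Bounded cohomology of groups and monoids}\label{sec:bc}

The bounded cohomology $H_b^n(S)=H^n_b(S;\R)$ of a monoid $S$ is the cohomology of the complex $\ell^\infty(S^\bullet)$ with differential
\begin{align*}
\delta f(s_1,\dots,s_{n+1})={}&f(s_2,\dots,s_{n+1})+\sum_{i=1}^n(-1)^if(s_1,\dots,s_is_{i+1},\dots,s_{n+1})\\
&+(-1)^{n+1}f(s_1,\dots,s_n).
\end{align*}
For a group $G$ we may equivalently use $G$-invariant bounded functions $c$ on $G^{n+1}$, via $f(g_1,\dots,g_n)=c(1,g_1,g_1g_2,\dots,g_1\cdots g_n)$ \cite{Fri17}. For the additive monoid $\N=\{0,1,\dots\}$ we have $H^n_b(\N)=0$ for all $n\geq1$: a bounded primitive of a cocycle is obtained by applying a translation-invariant mean to its first variable.

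\begin{defn}
A subgroup $H\leq G$ is \emph{boundedly trivial in $G$} if the restriction $H^n_b(G)\to H^n_b(H)$ is zero for every $n\geq1$.
\end{defn}

This property persists if we shrink $H$ or enlarge $G$. The following lemma allows us to test it on positive words. In degree two and for groups, the statement is due to Bouarich \cite{Bou95}. The proof uses Ellis's minimal ideal argument \cite{Ell69}, in its form for compact convex semigroups (see \cite{Mar21}).

\begin{lemma}\label{monoid}
Let $\pi\colon S\to H$ be a surjective homomorphism from a monoid to a group. Then $\pi^*\colon H^n_b(H)\to H^n_b(S)$ is injective for every $n$.
\end{lemma}

\begin{proof}
The means on $\ell^\infty(S)$ form a weak-$*$ compact convex set. We write them as integrals and multiply them by the rule
\[(\mu\nu)(f)=\int\Bigl(\int f(st)\,d\nu(t)\Bigr)d\mu(s).\]
This product is associative, and $\mu\mapsto\mu\nu$ is affine and continuous for each fixed $\nu$. For $h\in H$, let $\mathcal M_h$ be the non-empty compact convex set of means which give full mass to $\pi^{-1}(h)$. Then $\mathcal M_h\mathcal M_{h'}\subset\mathcal M_{hh'}$.

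By Zorn's lemma there is a minimal non-empty compact convex set $J\subset\mathcal M_1$ such that $\mathcal M_1J\subset J$. Minimality gives $\mathcal M_1\xi=J$ for every $\xi\in J$. If $\mu\in J$, right multiplication by $\mu$ is a continuous affine self-map of $J$, so it has a fixed point $\xi$. It then fixes every element of $\mathcal M_1\xi=J$. Choosing $e\in J$ and applying this to $\mu=\nu e$, we get
\[e\nu e=e\qquad\text{for all }\nu\in\mathcal M_1.\]
For $\nu,\nu'\in\mathcal M_h$ and $\kappa\in\mathcal M_{h^{-1}}$ it follows that
\[e\nu e=e\nu\,(e\kappa e\nu'e)=(e\nu e\kappa e)\,\nu'e=e\nu'e.\]
Thus $e\mathcal M_he$ consists of a single mean $\mu_h\in\mathcal M_h$, and consequently $\mu_h\mu_{h'}=\mu_{hh'}$. Define $\Phi\colon\ell^\infty(S^n)\to\ell^\infty(H^n)$ by
\[\Phi f(h_1,\dots,h_n)=\int\cdots\int f(s_1,\dots,s_n)\,d\mu_{h_n}(s_n)\cdots d\mu_{h_1}(s_1).\]
The map $\Phi$ commutes with the two outer terms of $\delta$ because means have mass one. It commutes with the inner terms because $\mu_{h_i}\mu_{h_{i+1}}=\mu_{h_ih_{i+1}}$; this requires no change in the order of integration. So $\Phi$ is a cochain map, and $\Phi\circ\pi^*=\id$.
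\end{proof}

\begin{prop}\label{trivial}
Let $H\leq G$ be generated as a monoid by the elements $\pi(x)$, $x\in X$. If the system $\mathcal E_k$ has a solution in $G$ for every $k$, then $H$ is boundedly trivial in $G$.
\end{prop}

\begin{proof}
We fix solutions and denote them by the same symbols as the unknowns. Extend $\pi$ to a surjection from the free monoid $X^*$ onto $H$. Let $n\geq1$ and let $c\colon G^{n+1}\to\R$ be a $G$-invariant bounded cocycle. By Lemma \ref{monoid}, it is enough to show that $\pi^*c$ is the coboundary of a bounded cochain on $X^*$.

Given words $s_1,s_2,\ldots\in X^*$ and a pair $(\lambda,v)\in\Lambda_k\times Q_k$, we set
\[h_i=\pi(s_1\cdots s_i),\qquad h_i'=h_i\,t_{\lambda,\,vs_1\cdots s_i}\qquad(i\geq0).\]
Denoting by $\mathbb E$ the uniform average over $(\lambda,v)$, we define cochains on $X^*$ by
\begin{align*}
c_k(s_1,\dots,s_n)&=\mathbb E\;c(h_0',\dots,h_n'),\\
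b_k(s_1,\dots,s_{n-1})&=\mathbb E\sum_{i=0}^{n-1}(-1)^i\,c(h_0,\dots,h_i,h_i',\dots,h_{n-1}').
\end{align*}
Omitting a pair $(h_i,h_i')$ with $i\geq1$ corresponds to the $i$-th term of $\delta$. Omitting $(h_0,h'_0)$ corresponds to the initial term, up to a left translation by $\pi(s_1)$ and the substitution $v\mapsto vs_1$. Neither of these affects the averages. Hence the prism identity and the cocycle condition give
\begin{equation}\label{eq:prism}
c_k-\pi^*c=\delta b_k,\qquad\|c_k\|_\infty\leq\|c\|_\infty,\qquad\|b_k\|_\infty\leq n\|c\|_\infty.
\end{equation}

Suppose that the word $s_1\cdots s_n$ has length $d\leq k$. Starting from $v$, it traces a directed path in $\Theta_k$, whose edges $e_1,\dots,e_d$ are distinct because of the girth. By \eqref{eq:system}, the element $(h'_{i-1})^{-1}h_i'$ is the product of the labels $\lambda(e_j)$ along the part of this path which corresponds to $s_i$. Since $c$ is $G$-invariant, Lemma \ref{labels}(ii) shows that $c_k(s_1,\dots,s_n)$ depends only on the lengths of $s_1,\dots,s_n$.

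Pass to a subsequence along which $c_k$ and $b_k$ converge pointwise. By \eqref{eq:prism}, the limits are bounded and satisfy $c_\infty-\pi^*c=\delta b_\infty$. The cocycle $c_\infty$ depends only on the lengths of its arguments, so it is the pullback of a bounded cocycle under the surjection $X^*\to\N$. Since $H^n_b(\N)=0$, the class of $\pi^*c$ vanishes.
\end{proof}

\subsection{Simplicial volume}

A connected open subset of $M$ is \emph{amenable} if its fundamental group has amenable image in $\pi_1(M)$. The following is a localized form of the vanishing theorem of Gromov and Ivanov \cite{Gro82, Iva87}, which is the case $O=\emptyset$.

\begin{lemma}\label{local}
Let $M$ be a closed connected oriented PL $n$-manifold, $n\geq1$, with a finite cover $\mathcal V$ by connected amenable open sets. Let $O\subset M$ be an open set such that:
\begin{itemize}
\item[(i)] whenever $n+1$ distinct members of $\mathcal V$ have a common point, they are all contained in $O$;
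\item[(ii)] the fundamental group of each component of $O$ has boundedly trivial image in $\pi_1(M)$.
\end{itemize}
Then $\|M\|=0$.
\end{lemma}

\begin{proof}
Let $G=\pi_1(M)$ and let $\wt{\mathcal V}$ be the set of components of the preimages in $\wt M$ of the members of $\mathcal V$. This is a $G$-set with amenable stabilizers. Therefore, for every $H\leq G$ and every non-empty $H$-invariant subset $\mathcal S\subset\wt{\mathcal V}$, the complex $\ell^\infty_{\alt}(\mathcal S^{\bullet+1})^H$ computes $H_b^\bullet(H)$, compatibly with restrictions \cite[Chapter 4]{Fri17}. Let $c\in\ell^\infty_{\alt}(\wt{\mathcal V}^{n+1})^G$ be a cocycle.

For a component $\wt O$ of the preimage of $O$, consider the members of $\wt{\mathcal V}$ contained in $\wt O$. By (ii), the restriction of $c$ to them has a bounded alternating primitive which is invariant under the stabilizer of $\wt O$. We choose such a primitive for one component in each $G$-orbit, extend it $G$-invariantly, and set it equal to zero on the remaining tuples. Only finitely many orbits are involved. After subtracting the coboundary of this cochain, we may assume that $c$ vanishes on every tuple whose members lie in a single $\wt O$. By (i), and since $c$ is alternating, $c$ then vanishes on every tuple whose members have a common point.

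Triangulate $M$ so finely that the closed star of each vertex lies in a member of $\mathcal V$. We can then assign equivariantly to each vertex $u$ of $\wt M$ a member $V_u\in\wt{\mathcal V}$ containing its closed star. The image of $[c]$ in $H^n(M;\R)$ is represented by the simplicial cocycle $(u_0,\dots,u_n)\mapsto c(V_{u_0},\dots,V_{u_n})$, which is zero. Hence every bounded class vanishes on $[M]$, and $\|M\|=0$ by the mapping theorem and duality \cite{Gro82}.
\end{proof}

\section{Toral stratifications and the reflection trick}\label{sec:toral}

We work in the PL category \cite{RS72}, and we use the following form of transversality.

\begin{rem}\label{transverse}
Let $W$ be a triangulated PL manifold and let $\phi\colon W\to\R^m$ be affine on simplices. Suppose that $\phi$ has rank $m$ on the open simplex $\sigma$ containing a point $w$. Then, near $w$, the map $\phi$ is PL equivalent to a projection $W'\times\R^m\to\R^m$, where $W'$ is a PL manifold. Indeed, near $w$ the manifold is the product of $\sigma$ with the cone on its link, and $\phi$ is the sum of an affine map of rank $m$ on the first factor and a PL map on the second. A shear along $\sigma$ removes the second summand.
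\end{rem}

\begin{defn}
A \emph{toral stratification} of a compact PL manifold $N$ is a finite partition of $N$ into \emph{strata} $S$ with the following properties:
\begin{itemize}
\item the closure $\overline S$ is a subpolyhedron and a union of strata;
\item there is a PL homeomorphism $\overline S\cong D^a\times T^b$ which takes $S$ to $\operatorname{int}(D^a)\times T^b$.
\end{itemize}
We call $b\geq0$ the \emph{rank} of $S$. The stratification is \emph{injective} if every $\overline S$ is $\pi_1$-injective in $N$.
\end{defn}

We write $S'\leq S$ if $S'\subset\overline S$. Note that $S'<S$ implies $\dim S'<\dim S$.

\begin{rem}
The boundary $\partial N$ is a union of strata. To see this, let $n=\dim N$ and triangulate $N$ so that all the $\overline S$ are subcomplexes. The $n$-dimensional strata miss $\partial N$. An open $(n-1)$-simplex in an $(n-1)$-dimensional stratum $S$ is a face of as many $n$-simplices as there are $n$-dimensional strata above $S$. So $\partial N$ is the closure of a union of $(n-1)$-dimensional strata.
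\end{rem}

\begin{prop}\label{reflection}
Let $N$ be a compact oriented aspherical PL $n$-manifold, $n\geq1$, with an injective toral stratification. Suppose that there is a connected open set $O\subset N\setminus\partial N$ such that:
\begin{itemize}
\item[(i)] $O$ contains every stratum whose closure contains a stratum of rank zero;
\item[(ii)] the image of $\pi_1(O)$ is boundedly trivial in $\pi_1(N)$.
\end{itemize}
Then there exists a closed oriented aspherical PL $n$-manifold $M$ with $\|M\|=0$ and $\chi(M)=2^d\chi(N)$ for some $d\geq0$.
\end{prop}

\begin{proof}
\emph{Construction.} Take a triangulation of $N$ in which all the $\overline S$ are subcomplexes, and pass to its barycentric subdivision. Let $\mathcal P$ be the order complex of the poset of strata. Sending each vertex to the stratum containing it defines a simplicial map $f\colon N\to\mathcal P$, whose barycentric coordinates we denote by $f_S$. A point $x$ lies in the largest stratum $S$ with $f_S(x)>0$. For each stratum $S\subset\partial N$ we define the \emph{mirror}
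\[N_S=\{x\in\partial N: f_S(x)\geq f_{S'}(x)\text{ for all }S'\}.\]
The mirrors are non-empty and cover $\partial N$. For $x\in\partial N$, the strata $S$ such that $x\in N_S$ form a chain, say with $m$ elements. The differences of the corresponding functions $f_S$ have rank $m-1$ on the open simplex containing $x$. Applying Remark \ref{transverse} to $\partial N$ and using a collar, we see that $N$ is modeled near $x$ on $\R^{n-m}\times[0,\infty)^m$, with the mirrors through $x$ as the $m$ facets.

Let $\mathcal D$ be the set of dimensions of the strata in $\partial N$, let $d=|\mathcal D|$, and let $(\varepsilon_i)_{i\in\mathcal D}$ be the standard basis of $(\Z/2)^{\mathcal D}$. We set
\[M=\bigl((\Z/2)^{\mathcal D}\times N\bigr)/\!\sim,\qquad(\gamma,x)\sim(\gamma+\varepsilon_{\dim S},x)\quad\text{for }x\in N_S.\]
Strata in a chain have distinct dimensions, so the local model shows that $M$ is a closed connected PL manifold. We orient the copies of $N$ according to the parity of $\gamma$. Each copy is a retract of $M$.

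\smallskip
\emph{Unions of mirrors.} Let $T$ be a non-empty chain of strata in $\partial N$, with largest element $S_T$. Consider the homotopy which linearly scales to zero the barycentric coordinates of the vertices outside $\bigcup_{S\in T}S$, and renormalizes. It deformation retracts both $\bigcup_{S\in T}N_S$ and $\bigcup_{S\in T}S$ onto the preimage under $f$ of the closed simplex $T$. Moreover, $\bigcup_{S\in T}S$ lies between $\operatorname{int}(D^a)\times T^b$ and $D^a\times T^b\cong\overline{S_T}$. Hence
\begin{equation}\label{eq:union}
\bigcup_{S\in T}N_S\simeq\overline{S_T}.
\end{equation}

\smallskip
\emph{Euler characteristic.} By (i), the strata in $\partial N$ have positive rank, so the spaces in \eqref{eq:union} have zero Euler characteristic. By inclusion-exclusion, so does $N_T=\bigcap_{S\in T}N_S$ for every non-empty chain $T$. Set $N_\emptyset=N$. An open cell of $N$ lying in exactly $m$ mirrors has $2^{d-m}=2^d(1-\frac12)^m$ copies in $M$. Therefore
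\[\chi(M)=2^d\sum_T\bigl(-\tfrac12\bigr)^{|T|}\chi(N_T)=2^d\chi(N).\]

\smallskip
\emph{Asphericity.} Stratify the contractible universal cover $\wt N$ by the components of the preimages of the strata, and define mirrors $\wt N_S$ by the same formula. By injectivity, the closures of these strata have the form $D^a\times\R^b$. So the proof of \eqref{eq:union} shows that $\bigcup_{S\in T}\wt N_S$ is contractible for every non-empty chain $T$.

Let $\mathcal W$ be the right-angled Coxeter group with a generator $r_S$ for each stratum $S\subset\partial\wt N$, where two generators commute when the strata are comparable. Let $\mathcal U=(\mathcal W\times\wt N)/\!\sim$, where $(w,x)\sim(wr_S,x)$ for $x\in\wt N_S$. The group $\mathcal W\rtimes\pi_1(N)$ acts properly on $\mathcal U$. The homomorphism to $(\Z/2)^{\mathcal D}$ which kills $\pi_1(N)$ and sends $r_S$ to $\varepsilon_{\dim S}$ is injective on point stabilizers. Its kernel therefore acts freely, and the quotient is $M$.

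We now apply Davis's argument (\cite{Dav83}, \cite[Sections 4.7 and 8.1]{Dav08}). Order the elements of a subgroup generated by finitely many $r_S$ by increasing length. For $w\neq1$, the chamber $w\wt N$ meets the union of the earlier ones in $\bigcup_{S\in T}w\wt N_S$, where $T=\{S:|wr_S|<|w|\}$. The corresponding generators commute pairwise, so $T$ is a non-empty chain. Thus each chamber is attached along a contractible subcomplex. It follows that $\mathcal U$ is a directed union of contractible subcomplexes, and $M$ is aspherical.

\smallskip
\emph{Simplicial volume.} Each $N_S$ is the preimage under $f$ of a subpolyhedron of $\mathcal P$, defined by the same inequalities in the subcomplex spanned by the boundary strata. Gluing $2^d$ copies of $\mathcal P$ along these subpolyhedra, we obtain a compact polyhedron $\mathcal K$ and a map $F\colon M\to\mathcal K$. Each fiber of $F$ lies in a copy of a single stratum, so it has a neighborhood whose fundamental group has abelian image in $\pi_1(M)$.

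Let $O_M\subset M$ be the union of the $2^d$ disjoint copies of $O$, and let $\mathcal K_0\subset\mathcal K$ be the union of the copies of the closed $n$-simplices of $\mathcal P$. Outside $\mathcal K_0$, the polyhedron $\mathcal K$ has dimension less than $n$. An $n$-simplex of $\mathcal P$ is a chain of strata of dimensions $0,1,\dots,n$. Its least element has rank zero, so all its elements lie in $O$. Hence $F^{-1}(\mathcal K_0)\subset O_M$.

Triangulate $(\mathcal K,\mathcal K_0)$ so finely that the components of the preimages of the open vertex stars are amenable, and are contained in $O_M$ when the vertex lies in $\mathcal K_0$. Finitely many of these components cover $M$. If $n+1$ of them have a common point, they come from the vertices of an $n$-simplex, so they lie in $O_M$. By (ii) and Lemma \ref{local}, we conclude that $\|M\|=0$.
\end{proof}

\section{Proof of Theorem \ref{killer} and Theorem \ref{typeF}}\label{sec:groups}

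\begin{proof}[Proof of Theorem \ref{killer}]
We may assume that $R$ has at least one circle. Let $X$ have two letters for each circle of $R$, one for each orientation. Let $C$ be obtained from $R$ by adjoining all the systems $\mathcal E_k$, $k\geq1$, with these oriented circles as coefficients. Its presentation is the union of a computable sequence of finite ones.

Given $f\colon R\to B$, the space $B\cup_fC$ is obtained from $B$ by adjoining $\mathcal E_1,\mathcal E_2,\dots$ in turn, with coefficients $\pi(x)=f_*(x)$. By Lemmas \ref{adjoin} and \ref{DR}, every stage is aspherical and $\pi_1$-injective in the next one. Hence $R\to C$ is admissible. Proposition \ref{finite} gives a finite connected 2-complex $Y$ and a map $C\to Y$ such that $R\to Y$ is admissible. Passing to a mapping cylinder, we may assume that $R$ is a subcomplex of $Y$. This proves (1).

The map $C\to Y$ carries the unknowns to solutions of all the $\mathcal E_k$ in $\pi_1(B\cup_fY)$. The coefficients generate $f_*\pi_1(R)$ as a monoid, so (2) follows from Proposition \ref{trivial}.
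\end{proof}

For Theorem \ref{typeF} we use an ascending HNN extension, as Fournier-Facio, L\"oh and Moraschini do in \cite{FLM21}. The device of conjugating all the generators to small cancellation words in a subgroup appears in the work of Ol'shanskii and Sapir \cite{OS02}.

\begin{proof}[Proof of Theorem \ref{typeF}]
Let $R$ be the wedge of two circles $a,b$, let $Y$ be given by Theorem \ref{killer}, and set $L=Y\vee K$. Taking $B=R$ in Theorem \ref{killer}, we see that $Y$, and hence $L$, is aspherical. Choose generators $g_1,\dots,g_m$ of $\pi_1(L)$, allowing repetitions, with $m>1-\chi(L)$. Choose words $w_1,\dots,w_m$ in $a,b$ which satisfy $C'(1/6)$ and are not proper powers. Let $Z$ be obtained from $L$ by adding a circle $t$ and 2-cells for the relations $tg_rt^{-1}=w_r$. It has the required dimension, and $\chi(Z)=\chi(L)-1+m>0$.

Consider the infinite cyclic cover of $Z$ dual to $t$, and collapse the line covering $t$. The result is a wedge of copies $L_j$ of $L$, $j\in\Z$, together with 2-cells which identify $g_r$ in $L_j$ with $w_r$ in $L_{j+1}$. For $-\infty\leq i\leq j<\infty$, let $Z_{i,j}$ consist of the copies with indices between $i$ and $j$ and of the 2-cells which join them. We pass from $Z_{i,j}$ to $Z_{i,j+1}$ in three steps:
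\begin{itemize}
\item we adjoin the equations $w_r(a,b)=g_r$ in two new unknowns $a,b$;
\item we attach $Y$ along the circles $a,b$;
\item we wedge on $K$.
\end{itemize}
By Lemma \ref{adjoin} and Theorem \ref{killer}, if $Z_{i,j}$ is aspherical, then so is $Z_{i,j+1}$, and the inclusion is $\pi_1$-injective. By induction, $Z_{i,j}$ is aspherical for all finite $i$. Taking increasing unions, we see that $Z_{-\infty,j}$ and $Z$ are aspherical.

The groups $H_j=\pi_1(Z_{-\infty,j})$ therefore form an increasing chain, which is shifted by $t$. So $G=\pi_1(Z)$ is an ascending HNN extension of $H_0$, and $H_0$ contains $\pi_1(K)$ as a free factor. The group $H_0$ is generated by the image of $\pi_1(L_0)$, so it lies in the subgroup generated by the circles $a,b$ of $L_1$. By Theorem \ref{killer}(2), $H_0$ is boundedly trivial in $G$. On the other hand, the base of an ascending HNN extension is co-amenable, so the restriction $H^n_b(G)\to H^n_b(H_0)$ is injective \cite{MP03}. Hence $H_b^n(G)=0$ for all $n\geq1$.
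\end{proof}

\section{Proof of Theorem \ref{main}}\label{sec:main}

We recall the statement.

\begin{reptheorem}{main}
For every even $n\geq10$ there exists a closed oriented aspherical PL $n$-manifold $M$ such that $\|M\|=0$ and $\chi(M)\neq0$.
\end{reptheorem}

\begin{proof}
Taking the product with a closed surface of genus two preserves all the required properties, by the product inequality for simplicial volume \cite{Gro82}. So we may assume that $n=10$. We construct a manifold $N$ with $\chi(N)=-8$ which satisfies the hypotheses of Proposition \ref{reflection}.

\medskip
\emph{Step 1: a product of surfaces.} Let $\Sigma$ be a torus with an open disc removed. We write $\Sigma=(S^1\times[0,1])\cup\Sigma'$, where $\partial\Sigma=S^1\times\{0\}$ and $\partial\Sigma'=S^1\times\{1\}$. Let $h\colon\Sigma\to[0,1]$ be the collar coordinate, extended by $1$ on $\Sigma'$. Let $P$ be the product of three closed oriented surfaces of genus two, and set
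\[N_0=\Sigma\times\Sigma\times P,\qquad H=\pi_1(N_0),\qquad\eta=h\times h\times\id\colon N_0\to[0,1]^2\times P.\]
Then $\partial N_0=\eta^{-1}(\ell\times P)$, where the arc $\ell$ is the union of the two sides of $[0,1]^2$ through the origin.

Choose a connected graph in $P$ whose fundamental group surjects onto $\pi_1(P)$. Its regular neighborhood is an orientable 6-dimensional 1-handlebody, so it has the form $P'\times I^3$, where $P'$ is a 3-dimensional handlebody and $I$ is a closed interval. We set
\[B=\partial(\Sigma\times\Sigma)\times P'.\]
This is a compact connected orientable 6-manifold, and $B\times I^3$ is a codimension-zero submanifold of $\partial N_0$. We identify $B$ with a slice of $B\times I^3$, so that $B=\eta^{-1}(\ell\times P')$. The map $\pi_1(B)\to H$ is surjective.

\medskip
\emph{Step 2: attaching $Y$.} Choose a finite wedge of circles $R$ and a $\pi_1$-surjective map $R\to B$. Let $Y$ be given by Theorem \ref{killer}; after collapsing a maximal tree, we may assume that it has a single vertex. We attach to $B\times[0,1]$, along the interior of $B\times\{1\}$, an orientable 1-handle for each 1-cell of $Y\setminus R$, and then a 2-handle for each 2-cell. This is possible because, after the 1-handles are attached, the upper boundary is an orientable 6-manifold which carries the fundamental group. So the attaching loops can be represented by disjoint embedded circles with product neighborhoods. We arrange that these circles cross each 1-handle $D^1\times D^6$ in arcs of the form $D^1\times\{p\}$.

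We obtain a compact orientable 7-manifold $W$, homotopy equivalent to $B\cup_RY$ relative to $B=B\times\{0\}$. Set
\[N_1=N_0\cup_{B\times I^3}(W\times I^3)\simeq N_0\cup_RY.\]
By Theorem \ref{killer}, $N_1$ is aspherical and $H$ is a boundedly trivial subgroup of $\pi_1(N_1)$. We regard $W$ as a slice of $W\times I^3$.

\begin{claim}
There is a PL map $g\colon W\to\overline W$ to a compact 2-dimensional polyhedron such that:
\begin{itemize}
\item[(a)] each component of each fiber of $g$ is aspherical and $\pi_1$-injective in $N_1$;
\item[(b)] on $B\times[0,1]$, the map $g$ is the composition of the projection to $B$, the map $\eta$, and a PL map on $\ell\times P'$.
\end{itemize}
\end{claim}

\begin{proof}[Proof of the claim]
An elementary collapse of $D^m\times[0,1]$ onto $D^m\times\{0\}$ comes with a PL projection. Composing these projections, we associate with any collapse a PL retraction under which the preimage of each subpolyhedron deformation retracts onto that subpolyhedron.

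In particular, there is a PL map $r\colon P'\to\Gamma$ onto a graph, with contractible fibers. Let $\beta=(\id\times r)\circ\eta\colon B\to\ell\times\Gamma$. Each fiber of $\beta$ is the product of a contractible subset of $P'$ with one of $S^1\times S^1$, $S^1\times\Sigma'$ and $\Sigma'\times S^1$, where the circles are parallel to $\partial\Sigma$. These fibers are aspherical and $\pi_1$-injective in $N_0$, hence in $N_1$.

Collapse each 2-handle of $W$ onto the union of its core and its attaching region. Then collapse each 1-handle onto the union of its attaching region, its core, and the strips joining the core to the arcs $D^1\times\{p\}$. Finally, project $B\times[0,1]$ to $B\times\{1\}$. This gives a PL retraction $\rho\colon W\to A$ of the kind above, where $A$ is the union of $B\cong B\times\{1\}$ and a polyhedron of dimension at most two.

Triangulate $(A,B)$ and $\ell\times\Gamma$ so that $\beta$ is simplicial, and take two derived subdivisions which keep it simplicial. Now $B$ is a full subcomplex, and the link of each vertex outside $B$ meets $B$ in an arc, a point or the empty set. We extend $\beta$ to a simplicial map $\beta'\colon A\to\overline W$, where $\overline W$ is obtained from $\ell\times\Gamma$ by adding a new vertex for each vertex outside $B$, together with the images of the simplices of $A$. Then $\dim\overline W=2$. Since $B$ is full, the fibers of $\beta'$ over $\ell\times\Gamma$ are those of $\beta$. Any other fiber is a point, or is homeomorphic to a subpolyhedron of one of the arcs just mentioned, so its components are contractible. The map $g=\beta'\circ\rho$ satisfies (a) and (b).
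\end{proof}

\emph{Step 3: inserting circles.} Subdivide so that $g$ is simplicial. Then pass to the barycentric subdivision of $\overline W$ and to a derived subdivision of $W$ for which $g$ remains simplicial. A vertex of the subdivided $\overline W$ has \emph{type} $j\in\{0,1,2\}$ if it is the barycenter of a $j$-simplex. Let $g_j(w)$ be the sum of the barycentric coordinates of $g(w)$ at the vertices of type $j$. The functions $g_j$ are affine on simplices, they take the values $0$ and $1$ at the vertices, and $g_0+g_1+g_2=1$.

Write the circle as the union of two closed arcs $I$ and $I'$ with common endpoints. We define
\begin{gather*}
W^\#=\bigl\{(w,\theta_0,\theta_1,\theta_2)\in W\times T^3:\ \theta_j\in I\text{ whenever }g_j(w)<\tfrac14\bigr\},\\
N=N_0\cup_{B\times I^3}W^\#.
\end{gather*}
Let $w\in W$ and $J=\{j:g_j(w)=\frac14\}$. Some $g_j$ with $j\notin J$ is positive at $w$, so $(g_j)_{j\in J}$ has rank $|J|$ on the open simplex containing $w$. By Remark \ref{transverse}, over a neighborhood of $w$ the space $W^\#$ is locally the product of a manifold with $|J|$ copies of the surface
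\[\bigl\{(u,\theta)\in\R\times S^1: u\geq\tfrac14\text{ or }\theta\in I\bigr\}.\]
Thus $W^\#$ is a codimension-zero submanifold of $W\times T^3$, and $N$ is a compact connected orientable PL 10-manifold. It contains $N_1$, and a retraction $S^1\to I$ induces a retraction $p\colon N\to N_1$.

\begin{claim}
The manifold $N$ is aspherical. If $g_j(w)\geq\frac14$ for all $j$ in a set $J\subset\{0,1,2\}$, then the coordinate torus $T^J$ over $w$ is $\pi_1$-injective in $N$.
\end{claim}

\begin{proof}[Proof of the claim]
Let $\wt W$ be the preimage of $W$ in the contractible universal cover $\wt N_1$. By (a), the components of the fibers of $\wt W\to\overline W$ are contractible. Recall that a simplicial map is a product over each open simplex of its target. So, by collapsing each component of each fiber to a point, we obtain a regular cell complex whose closed cells are mapped homeomorphically to simplices of $\overline W$ (taken before the barycentric subdivision). Let $L$ be the barycentric subdivision of this cell complex. It is a flag complex, its vertices inherit types, and $\wt W\to L$ is a surjective simplicial map with contractible fibers.

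For a vertex $v$ of $L$, let $U_v\subset\wt W$ be the set where the $v$-th barycentric coordinate is at least $\frac14$. The preimage of $\{g_j\geq\frac14\}$ in $\wt W$ is the topological disjoint union of the $U_v$ with $v$ of type $j$. For a non-empty set $\tau$ of vertices, $U_\tau=\bigcap_{v\in\tau}U_v$ is empty unless $\tau$ is a simplex. In that case, scaling the other coordinates to zero deformation retracts $U_\tau$ onto the preimage of a non-empty convex subset of the interior of $\tau$. Hence $U_\tau$ is contractible.

Let $\widehat N\to N$ be the pullback of $\wt N_1\to N_1$ under $p$. It is obtained from $\wt N_1$ by attaching, for the simplices $\tau$ of $L$ in order of increasing dimension, the spaces
\[U_\tau\times I^{3-|\tau|}\times(I')^\tau\qquad\text{along}\qquad U_\tau\times I^{3-|\tau|}\times\partial\bigl((I')^\tau\bigr).\]
The Salvetti complex of $L$ is the union of the coordinate tori $(S^1/I)^\tau$. It is obtained from a point by attaching the cubes $(I')^\tau$ in the same order. We map $\widehat N$ to it as follows. The subspace $\wt N_1$ goes to the base point. For a vertex $v$ of type $j$, the $v$-th coordinate of the image of $(w,\theta)$ is the class of $\theta_j$ if $w\in U_v$, and it is the base point otherwise. This map is continuous, and on each attached piece it is the projection to $(I')^\tau$. Since $\wt N_1$ and the $U_\tau$ are contractible, it is a homotopy equivalence by the gluing lemma.

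The Salvetti complex of a flag complex is aspherical \cite{CD95}, and its coordinate tori are retracts. A lift of the torus $T^J$ in the statement is mapped to one of them by a homotopy equivalence. Both assertions follow.
\end{proof}

\emph{Step 4: the stratification.} Fix a triangulation of $\Sigma'$, and denote the coordinates on $[0,1]^2$ by $h_1,h_2$. Consider a subpolyhedron of $[0,1]^2\times P$, triangulated so that the loci $h_i=0$ and $h_i=1$ are subcomplexes. The preimage under $\eta$ of an open simplex $\sigma$ is $\sigma\times F_1\times F_2$, where $F_i=S^1$ if $h_i<1$ on $\sigma$, and $F_i=\Sigma'$ otherwise. By decomposing each factor $\Sigma'$ into open simplices, we obtain a toral stratification of the preimage of the subpolyhedron. Its tori are products of circles parallel to $\partial\Sigma$, so they are $\pi_1$-injective in $N_0$.

We first apply this to $\ell\times P'$. By (b), we can choose the triangulation so that the sign of each $g_j-\frac14$ is constant on each stratum of $B$. All these strata have positive rank, since $h_1h_2=0$ on $\ell$. We then apply it to $[0,1]^2\times P$, with a triangulation in which the products of the simplices of $\ell\times P'$ with the faces of $I^3$ are subcomplexes. This stratifies $N_0$, and the union of the strata of rank zero is $\Sigma'\times\Sigma'\times P$.

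We stratify $W$ by the sets $S\times\{0\}$ and $S\times(0,1)$, where $S$ is a stratum of $B$, and by the open simplices of a triangulation of $W\setminus(B\times[0,1))$. We choose the latter so that each $\overline S\times\{1\}$ is a subcomplex and the sign of each $g_j-\frac14$ is constant on open simplices. We say that $j$ is \emph{active} on a stratum $S$ of $W$ if $S$ lies in the open set
\[\{g_j>\tfrac14\}\setminus(B\times\{0\}).\]
Now consider the sets $S\times C_0\times C_1\times C_2$, where $C_j=S^1$ if $j$ is active on $S$, and otherwise $C_j$ is one of the four open cells of $S^1=I\cup I'$. If $S'\leq S$ and $j$ is active on $S'$, then $j$ is active on $S$. Hence these sets form a toral stratification of $W\times T^3$, and $W^\#$ is a closed union of strata. The strata contained in $B\times\{0\}\times I^3$ are unions of strata of $N_0$, and we replace them by the latter. This gives a toral stratification of $N$.

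Every stratum in $W^\#$ has positive rank. Over $B\times\{0\}$ this holds because the strata of $B$ have positive rank. Elsewhere some index is active, because $\max_jg_j\geq\frac13$. So the strata of rank zero in $N$ make up $\Sigma'\times\Sigma'\times P$. The other strata do not contribute to the Euler characteristic, and therefore
\[\chi(N)=\chi(\Sigma')^2\chi(P)=-8.\]

The stratification is injective. For the strata in $N_0$ this is clear, since $H$ injects in $\pi_1(N_1)$ and $N_1$ is a retract of $N$. Any other stratum has fundamental group $\pi_1(S)\times\Z^J$, where $S$ is a stratum of $W$ and $J$ is the set of indices active on $S$. The homomorphism $p_*$ kills $\Z^J$. It is injective on $\pi_1(S)$, which is either trivial or carried by a torus of a stratum of $B$. Hence the kernel of $\pi_1(S)\times\Z^J\to\pi_1(N)$ lies in $\Z^J$, and it is trivial by the claim in Step 3.

\medskip
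\emph{Conclusion.} Let $O=N_0\setminus\partial N_0$. This is a connected open subset of $N\setminus\partial N$. Its complement $\partial N_0\cup W^\#$ is a closed union of strata of positive rank, so $O$ contains every stratum whose closure contains a stratum of rank zero. The group $\pi_1(O)=H$ is boundedly trivial in $\pi_1(N_1)$, hence in $\pi_1(N)$. By Proposition \ref{reflection}, there is a closed oriented aspherical PL 10-manifold $M$ with $\|M\|=0$ and $\chi(M)=-2^{d+3}\neq0$.
\end{proof}

\end{document}
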